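\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvol}{\,{\rm dvol}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[The Norm of the X-Ray Transform]{The Norm of the X-Ray Transform in Spaces without Conjugate Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this article, we find the best constant in the endpoint $L^{(n+1)/2}\to L^{n+1}$ estimate for the geodesic X-ray transform on simple manifolds and on complete simply connected manifolds without conjugate points. It is the Euclidean constant, for every metric. We also classify the extremizers, and show that in dimensions $2$ and $3$ a pair of conjugate points always makes the constant larger.
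\end{abstract}

\maketitle

\section{Introduction}

The X-ray transform of a function $f$ on $\R^n$, $n\geq 2$, is the function
\[ If(\gamma)=\int f(\gamma(t))\,dt \]
on the space $\mc{G}$ of oriented lines. It is bounded from $L^{(n+1)/2}(\R^n)$ to $L^{n+1}(\mc{G})$, and this is the endpoint of its dilation invariant $L^p\to L^q$ estimates; see Oberlin-Stein \cite{OS}, Drury \cite{Dru} and Christ \cite{Ch1}. Baernstein-Loss \cite{BL} conjectured that $(1+|x|^2)^{-1}$ is an extremizer. This was proved by Christ \cite{Ch2} for $n=2$ and by Drouot \cite{Dro1} for all $n$, and the classification of extremizers was completed by Flock \cite{Fl}. Writing $\omega_k$ for the volume of the unit sphere $\mathbb{S}^k$, the sharp inequality is
\begin{equation}\label{main}
\|If\|_{L^{n+1}(\mc{G})}^{n+1}\leq C_n\|f\|_{L^p}^{n+1},\qquad p:=\frac{n+1}{2},\qquad C_n:=\frac{2\pi^n\omega_{n-1}}{\omega_n}.
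\end{equation}
Drouot \cite{Dro2} then obtained the sharp form of the inequality on the sphere and on hyperbolic space.\\

Our purpose is to solve the same problem in variable curvature. Let $(M,g)$ be a smooth connected Riemannian manifold of dimension $n\geq2$, without boundary and not necessarily complete. We call it \emph{geodesically injective} if, for each $x\in M$, the map $\exp_x$ is an injective immersion on its domain of definition. In other words, there are no conjugate points and two points are joined by at most one geodesic. We call it \emph{convex} if in addition each $\exp_x$ is onto. Both properties hold for complete simply connected manifolds without conjugate points, for the interior of a simple manifold, and for an open hemisphere.

On a geodesically injective manifold, the space $\mc{G}$ of oriented maximal geodesics carries the Liouville measure $\mu$, see Subsection \ref{secmeasure}, and $If(\gamma)$ is the integral of $f$ along $\gamma$ with respect to arc length.

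\begin{theorem}\label{th1}
Let $(M,g)$ be geodesically injective. Then:\\
i) The inequality \eqref{main} holds for all $f\in L^p(M)$, and $C_n$ is the best constant on $(M,g)$.\\
ii) Assume that $(M,g)$ is also convex, and let $f\geq 0$ be a non-zero element of $L^p(M)$. Equality holds in \eqref{main} if and only if, up to isometry, either $M$ is the Euclidean space $\R^n$ and $f(x)=1/Q(1,x)$, or $M$ is an open hemisphere of a round sphere centered at $0\in\R^{n+1}$ and $f=1/Q$. In both cases $Q$ is a positive definite quadratic form on $\R^{n+1}$.
\end{theorem}

No bound on the curvature, the volume or the diameter is assumed. Interpolating with the $L^1\to L^1$ bound, whose constant is $\omega_{n-1}$, also gives the estimates $L^r\to L^{(n-1)r/(n-r)}$ for $1\leq r\leq p$ with constants depending only on $n$.

To our knowledge, the best constant was known only in constant curvature, where the proofs use rearrangements or projective symmetries. For general metrics, Minicozzi-Sogge \cite{MS} showed that the related Nikodym maximal function over short geodesics satisfies bounds at the exponent $(n+1)/2$, and that in odd dimensions this exponent cannot in general be improved. The constants in these bounds depend on the metric.

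The proof relies on three earlier ideas. Integrating over pairs of points on a line is the method of Drury \cite{Dru}, and Dann-Paouris-Pivovarov \cite{DPP} used it to derive sharp inequalities in $\R^n$ from inequalities on each plane. The lower bound for the Jacobian of the exponential map in Lemma \ref{jacobi} is the one in the proof of the Berger-Kazdan inequality \cite{Be,BK}, which Croke \cite{Cr} applied to domains. The last input is the reversed Hardy-Littlewood-Sobolev inequality \cite{Bec,DZ,NN}. The observation that links them is that, at the exponent $p$, the weights in the Berger-Kazdan bound are exactly absorbed by a change of parameter along the geodesic.\\

Next we ask what happens in the presence of conjugate points. Let $d\Sigma$ be the Liouville measure of the unit tangent bundle $SM$. On any Riemannian manifold we set, for $f\geq0$,
\begin{equation}\label{defN}
N(f):=\int_{SM}f\,(If)^n\,d\Sigma,\qquad \|I\|^{n+1}:=\sup_{f\geq0,\ 0<\|f\|_{L^p}<\infty}\frac{N(f)}{\|f\|_{L^p}^{n+1}},
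\end{equation}
where $If$ is viewed as a flow invariant function on $SM$. If $M$ is geodesically injective, then $N(f)=\|If\|^{n+1}_{L^{n+1}(\mc{G})}$ and $\|I\|$ is the operator norm.

\begin{theorem}\label{th2}
Let $(M,g)$ have dimension $n\in\{2,3\}$. If $g$ has a pair of conjugate points, then $\|I\|^{n+1}>C_n$. In particular, a complete simply connected manifold of dimension $2$ or $3$ has no conjugate points if and only if its X-ray transform has the Euclidean norm.
\end{theorem}

The proof uses a concentrated extremizer with a correction far from its center, in the manner of Schoen's test functions for the Yamabe problem \cite{Sc}. It needs $|t|^{-2/(n-1)}$ to be non-integrable at $0$. We do not know whether Theorem \ref{th2} holds for $n\geq4$.\\

Our last result concerns the kinetic transport equation. Let $\varphi_t$ be the geodesic flow on $TM$. For an initial density $F$ on $TM$, the spatial density at time $t$ is
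\[ \rho_F(t,x):=\int_{T_xM}F(\varphi_{-t}(x,\xi))\,d\xi .\]

\begin{theorem}\label{th3}
Let $(M,g)$ be complete, simply connected and without conjugate points. Then
\[ \|\rho_F\|_{L^{(n+2)/n}(\R\times M)}\leq \Big(\frac{C_{n+1}}{2}\Big)^{\frac{1}{n+2}}\|F\|_{L^{(n+2)/(n+1)}(TM)},\]
and the constant is the best possible on $(M,g)$.
\end{theorem}

On $\R^n$ this Strichartz estimate is due to Castella-Perthame \cite{CP}, and its sharp form is equivalent to \eqref{main} in dimension $n+1$; see \cite{BBI}. The usual proof starts from a dispersive estimate, which amounts to a pointwise lower bound for the Jacobian of the exponential map. Theorem \ref{th3} is global in time and assumes no such bound.

\section{Geometric Preliminaries}

\subsection{The space of geodesics and its measure}\label{secmeasure}

For $z=(x,v)\in SM$, let $\gamma_z$ be the maximal geodesic with initial data $z$ and let $(\tau_-(z),\tau_+(z))$ be its interval of definition. We write $\varphi_t$ for the geodesic flow and $X$ for its generator. Functions on $M$ are identified with their lifts to $SM$. For a Borel function $a\geq0$ on $SM$, set
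\[ Ia(z):=\int_{\tau_-(z)}^{\tau_+(z)}a(\varphi_t(z))\,dt .\]
The map $\varphi_t$ is a measure preserving bijection from $\{\tau_-<t<\tau_+\}$ to $\{\tau_-<-t<\tau_+\}$. Fubini's theorem therefore gives
\begin{equation}\label{sym}
\int_{SM}a\,Ib\,d\Sigma=\int_{SM}b\,Ia\,d\Sigma,\qquad a,b\geq0 .
\end{equation}
We identify measurable functions on $\mc{G}$ with flow invariant Borel functions on $SM$. The following is Santal\'o's formula in the form that we need.

\begin{lemma}\label{santalo}
If $(M,g)$ is geodesically injective, there is a unique measure $\mu$ on $\mc{G}$ such that
\begin{equation}\label{sant}
\int_{\mc{G}}Ia\,d\mu=\int_{SM}a\,d\Sigma\qquad\textrm{for all }a\geq0 .
\end{equation}
An invariant set is $\mu$-null if and only if it is $\Sigma$-null.
\end{lemma}
\begin{proof}
Cover $M$ by strongly convex balls $B_1,B_2,\dots$ of radius at most $1$. By uniqueness of geodesics, each geodesic meets $B_i$ in a single interval, of length at most $2$. Thus $\psi:=\sum_i2^{-i}1_{B_i}$ is positive and $0<I\psi\leq2$. For an invariant set $\mc{A}$, define $\mu(\mc{A}):=\int_{\mc{A}}(\psi/I\psi)\,d\Sigma$. Since $I(\psi/I\psi)=1$, the identity \eqref{sant} follows from \eqref{sym}. Taking $a=1_{\mc{A}}\,\psi/I\psi$ in \eqref{sant} gives uniqueness. The last claim holds because $\psi/I\psi>0$.
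\end{proof}

The choice $a=f(If)^n$ shows that $N(f)=\|If\|_{L^{n+1}(\mc{G})}^{n+1}$, as stated after \eqref{defN}.

\subsection{Jacobi tensors}

Let $\Lambda\subset\R$ be an open interval and let $R(t)$, $t\in\Lambda$, be a smooth family of symmetric $d\times d$ matrices. For $s\in\Lambda$, define $A_s$ and $J$ by
\[ A_s''+RA_s=0,\qquad A_s(s)=0,\qquad A_s'(s)=\Id,\qquad J(s,t):=\det A_s(t).\]
We say that $R$ has no conjugate points if $J(s,t)\neq0$ for $s\neq t$.

\begin{lemma}\label{jacobi}
Assume that $R$ has no conjugate points. There are smooth functions $\phi>0$ and $\sigma$ on $\Lambda$, with $\sigma'=\phi^{-2}$, such that
\begin{equation}\label{lower}
J(s,t)^{1/d}\geq\phi(s)\phi(t)\big(\sigma(t)-\sigma(s)\big),\qquad s<t .
\end{equation}
If equality holds for almost all $s<t$, then $R=-(\phi''/\phi)\Id$.
\end{lemma}
\begin{proof}
We first recall Green's construction \cite{Gr} of a symmetric solution of $U'+U^2+R=0$ on all of $\Lambda$. The matrix $U_r:=A_r'A_r^{-1}$ is a symmetric solution on $\Lambda\setminus\{r\}$. Let $s<t<r$. Then $-\cjg U_r(t)e,e\cjd$ is the minimum of the index form on $[t,r]$ among fields with boundary values $e,0$. Likewise, $\cjg U_s(t)e,e\cjd$ is its minimum on $[s,t]$ among fields with boundary values $0,e$. Hence $U_r(t)$ increases with $r$, and $U_r(t)\leq U_s(t)$ because the index form is positive on $[s,r]$. As $r\to\sup\Lambda$, the matrices $U_r$ converge locally boundedly to the desired solution $U$.

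Let $D$ solve $D'=UD$ with $D=\Id$ at some point, and put $G:=(D^TD)^{-1}$. Using $(D^{-T})'=-UD^{-T}$, one checks by differentiation that
\[ A_s(t)=D(t)\,S\,D(s)^T,\qquad S:=\int_s^tG(u)\,du .\]
Set $\phi:=(\det D)^{1/d}$, so that $(\det G)^{1/d}=\phi^{-2}$, and let $\sigma$ be a primitive of $\phi^{-2}$. The inequality of arithmetic and geometric means gives
\[ \frac{\phi(u)^{-2}}{(\det S)^{1/d}}=\det\big(S^{-1}G(u)\big)^{1/d}\leq\frac1d\tr\big(S^{-1}G(u)\big).\]
Integrating over $[s,t]$, we get $\sigma(t)-\sigma(s)\leq(\det S)^{1/d}$, which is \eqref{lower}.

In case of equality, $S^{-1}G(u)$ is scalar for all $u\in[s,t]$, so $\phi^{-2}D^TD$ is constant on $[s,t]$. Differentiating gives $U=(\phi'/\phi)\Id$, and then $R=-U'-U^2=-(\phi''/\phi)\Id$.
\end{proof}

Along a unit speed geodesic $\gamma_z$ we take $d=n-1$, with $R$ the curvature operator in a parallel normal frame, and we write $J_z$ for $J$. The Jacobian of the polar coordinates $(t,v)\mapsto\exp_x(tv)$ is then $|J_{(x,v)}(0,t)|$.

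\section{The sharp inequality}

\subsection{An inequality along one geodesic}

We use the reversed Hardy-Littlewood-Sobolev inequality on the line, proved by Dou-Zhu \cite{DZ}; see also Beckner \cite{Bec} and Ng\^o-Nguyen \cite{NN}. It states that for $\lambda>0$ and $r=2/(2+\lambda)$, the minimum of
\[ \|u\|_{L^r}^{-2}\iint_{\R^2}u(x)u(y)|x-y|^\lambda\,dx\,dy \]
over non-zero $u\geq0$ in $L^r(\R)$ is attained exactly by the functions $c\,(a^2+(x-b)^2)^{-(2+\lambda)/2}$ with $a,c>0$ and $b\in\R$.

Take $\lambda=d$ and $u=k^{(d+2)/2}$. For $k=(1+x^2)^{-1}$ we have $\int k=\pi$, and the substitution $x=\tan\theta$ gives
\[ \iint_{x<y}u(x)u(y)(y-x)^d\,dx\,dy=\int_0^\pi(\pi-\theta)\sin^d\theta\,d\theta=\frac{\pi\omega_{d+1}}{2\omega_d}.\]
Therefore, for all measurable $k\geq0$ (by truncation if $k$ is not integrable),
\begin{equation}\label{rhls}
\Big(\int_\R k\Big)^{d+2}\leq C_{d+1}\iint_{x<y}\big(k(x)k(y)\big)^{\frac{d+2}{2}}(y-x)^d\,dx\,dy .
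\end{equation}
When $0<\int k<\infty$, equality holds exactly for $k=c/(a^2+(x-b)^2)$.

\begin{proposition}\label{line}
Assume that $R$ has no conjugate points on $\Lambda$. For all measurable $f\geq0$ on $\Lambda$,
\begin{equation}\label{lineineq}
\Big(\int_\Lambda f\Big)^{d+2}\leq C_{d+1}\iint_{s<t}\big(f(s)f(t)\big)^{\frac{d+2}{2}}J(s,t)\,ds\,dt .
\end{equation}
If equality holds and $0<\int f<\infty$, then:\\
1) $R=\kappa\Id$ for a function $\kappa$ on $\Lambda$.\\
2) The equation $y''+\kappa y=0$ has a positive solution $\phi$ such that $\int\phi^{-2}$ diverges at both ends of $\Lambda$.\\
3) $1/f=y_1^2+y_2^2$ almost everywhere, for two solutions $y_1,y_2$ of this equation whose Wronskian is $\pi/\int f$.
\end{proposition}
\begin{proof}
Let $\phi,\sigma$ be as in Lemma \ref{jacobi}. Define $k(\sigma(t)):=f(t)\phi(t)^2$, and $k:=0$ outside $\sigma(\Lambda)$. Since $d\sigma=\phi^{-2}dt$,
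\[ k\,d\sigma=f\,dt,\qquad k^{\frac{d+2}{2}}\,d\sigma=f^{\frac{d+2}{2}}\phi^d\,dt .\]
Thus \eqref{rhls} becomes \eqref{lineineq} with $\big(\phi(s)\phi(t)(\sigma(t)-\sigma(s))\big)^d$ in place of $J(s,t)$, and we conclude by \eqref{lower}.

If equality holds, then $k=c/(a^2+(\sigma-b)^2)$ almost everywhere on $\R$. It follows that $\sigma(\Lambda)=\R$ and that $f>0$ almost everywhere, so \eqref{lower} is an equality for almost all $s<t$. This gives 1) and 2) with $\kappa=-\phi''/\phi$. For 3), take $y_1=a\phi/\sqrt c$ and $y_2=(\sigma-b)\phi/\sqrt c$. Their Wronskian is $a/c$, while $\int f=\pi c/a$.
\end{proof}

\subsection{Test functions}

In this subsection $(M,g)$ is an arbitrary Riemannian manifold. Fix $x_0\in M$, let $r$ be the distance to $x_0$, and set
\[ f_\eps:=\frac{1_{\{r<2\delta\}}}{\eps^2+r^2},\qquad \alpha:=\pi^n\int_{\R^{n-1}}(1+|w|^2)^{-n/2}\,dw .\]

\begin{proposition}\label{test}
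For each small enough $\delta>0$ there is a constant $C_0$ with the following property. For every continuous $h\geq0$ with compact support in $\{r>2\delta\}$,
\[ \liminf_{\eps\to0}\ \eps\Big(N(f_\eps+h)-C_n\|f_\eps+h\|_{L^p}^{n+1}\Big)\geq n\alpha\int_{S_{x_0}M}Ih\,dv-C_n\omega_n\|h\|_{L^p}^p-C_0 .\]
In particular $\|I\|^{n+1}\geq C_n$.
\end{proposition}
\begin{proof}
The constants $C$ below depend on $x_0$ and $\delta$, but not on $\eps$ or $h$. We will use
\[ \int_{\R^n}(1+|y|^2)^{-p}\,dy=\frac{\omega_n}{2},\qquad \int_{\R^{n-1}}(1+|w|^2)^{-p}\,dw=\frac{\omega_n}{2\pi}.\]
The volume density in normal coordinates is $1+\mc{O}(r^2)$, and $f_\eps$, $h$ have disjoint supports. Hence
\begin{equation}\label{normf}
\|f_\eps+h\|_{L^p}^p\leq\frac{\omega_n}{2\eps}+C+\|h\|_{L^p}^p .
\end{equation}

For $v\in S_{x_0}M$, $w\in v^\perp$ with $|w|<\delta$, and $|t|<\delta$, put
\[ \Psi(t,v,w):=\varphi_t\big(\exp_{x_0}w,\,P_wv\big),\]
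where $P_w$ is the parallel transport along the radial geodesic. On the compact set $\{t=0,w=0\}$ the map $\Psi$ is injective, and its differential is an isometry for the Sasaki metric. So for small $\delta$ it is a diffeomorphism onto its image. As the flow preserves $d\Sigma$, we have $\Psi^*d\Sigma=m(v,w)\,dt\,dw\,dv$ with $m\geq1-C|w|>0$.

In normal coordinates the Christoffel symbols are $\mc{O}(r)$. The base point of $\Psi(t,v,w)$ is therefore $w+tv+\mc{O}(\ell^3)$, where $\ell^2=|w|^2+t^2$, and it lies in $\{r<2\delta\}$. At this point $r^2\leq\ell^2+C\ell^4$, so $f_\eps\geq(\eps^2+\ell^2)^{-1}-C$. Integrating in $t$,
\[ F_\eps(v,w):=\int_{-\delta}^{\delta}f_\eps(\Psi(t,v,w))\,dt\geq E_\eps(w)-C,\qquad E_\eps(w):=\frac{\pi}{\sqrt{\eps^2+|w|^2}} .\]
On the image of $\Psi$ we have $I(f_\eps+h)\geq F_\eps+Ih$. Restricting the integral in \eqref{defN} to this image gives
\begin{equation}\label{Nlower}
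N(f_\eps+h)\geq\iint mF_\eps(F_\eps+Ih)^n\,dw\,dv\geq\iint m\big(F_\eps^{n+1}+nF_\eps^n\,Ih\big)\,dw\,dv .
\end{equation}

Since $F_\eps\geq\max(E_\eps-C,0)$ and $|w|E_\eps\leq\pi$, we have $mF_\eps^{n+1}\geq E_\eps^{n+1}-CE_\eps^n$. Moreover $\int E_\eps^n\,dw\leq\alpha/\eps$, and the integral of $E_\eps^{n+1}$ over $\{|w|\geq\delta\}$ is bounded. Thus
\begin{equation}\label{leading}
\iint mF_\eps^{n+1}\,dw\,dv\geq\frac{\pi^n\omega_{n-1}\omega_n}{2\eps^2}-\frac C\eps=C_n\Big(\frac{\omega_n}{2\eps}\Big)^2-\frac C\eps .
\end{equation}
The function $Ih$ is lower semicontinuous. Substituting $w=\eps w'$ and applying Fatou's lemma, we get
\[ \liminf_{\eps\to0}\ \eps\iint mF_\eps^n\,Ih\,dw\,dv\geq\alpha\int_{S_{x_0}M}Ih\,dv .\]
Together with \eqref{Nlower}, \eqref{leading} and the square of \eqref{normf}, this proves the first claim. The second follows from the same three inequalities with $h=0$.
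\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, i)]
Since $|If|\leq I|f|$, we may assume $f\geq0$. For $z=(x,v)\in SM$ set
\[ b(z):=f(x)^p\int_0^{\tau_+(z)}f(\gamma_z(t))^p\,J_z(0,t)\,dt .\]
Then $Ib$ is the double integral in \eqref{lineineq} with $d=n-1$, so $(If)^{n+1}\leq C_n\,Ib$ on $\mc{G}$. Using \eqref{sant}, then polar coordinates centered at $x$ and the injectivity of $\exp_x$, we obtain
\begin{equation}\label{chain}
\int_{\mc{G}}(If)^{n+1}\,d\mu\leq C_n\int_{SM}b\,d\Sigma\leq C_n\Big(\int_Mf^p\dvol\Big)^2 .
\end{equation}
This is \eqref{main}. The constant is the best one by Proposition \ref{test}.
\end{proof}

\subsection{Extremizers}

In the next three lemmas $(M,g)$ is geodesically injective and convex, and $f\geq0$ is a non-zero element of $L^p(M)$ for which \eqref{main} is an equality. We set $q:=1/f$.

\begin{lemma}\label{EL}
There is $c>0$ such that, for almost all $x\in M$,
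\begin{equation}\label{euler}
\int_{S_xM}(If)^n\,dv=c\,f(x)^{p-1}.
\end{equation}
Moreover $q\in L^\infty_{\rm loc}(M)$.
\end{lemma}
\begin{proof}
Let $\Theta(x)$ be the left hand side of \eqref{euler}. For $h\geq0$, the formula \eqref{sant}, H\"older's inequality and \eqref{main} give
\[ \int_Mh\,\Theta\dvol=\int_{\mc{G}}(If)^n\,Ih\,d\mu\leq C_n\|f\|_{L^p}^n\|h\|_{L^p},\]
with equality for $h=f$. So the pair $f,\Theta$ realizes equality in H\"older's inequality, which gives \eqref{euler}.

The map $(x,\xi)\mapsto(x,\exp_x\xi)$ is a diffeomorphism from its domain onto $M\times M$. Hence the Jacobian $\mc{J}(x,y)$ at $y$ of the polar coordinates centered at $x$ is bounded on compact subsets of $M\times M$. By Jensen's inequality,
\[ \Theta(x)\geq\omega_{n-1}^{1-n}\Big(\int_{S_xM}If\,dv\Big)^n\geq\omega_{n-1}^{1-n}\Big(\int_M\frac{f(y)}{\mc{J}(x,y)}\dvol(y)\Big)^n .\]
The right hand side has a positive lower bound on each compact set, and so does $f$ by \eqref{euler}.
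\end{proof}

Both inequalities in \eqref{chain} are equalities, and $0<If<\infty$ almost everywhere. The conclusions 1), 2), 3) of Proposition \ref{line} thus hold on almost every geodesic. In 1), the function $\kappa$ is the restriction of the smooth function $\kappa(x,v):={\rm Ric}(v,v)/(n-1)$ on $SM$.

\begin{lemma}\label{smooth}
The function $q$ agrees almost everywhere with a smooth function, which satisfies
\begin{equation}\label{third}
Pq:=X^3q+4\kappa\,Xq+2(X\kappa)\,q=0\quad\textrm{on }SM,
\end{equation}
\begin{equation}\label{integral}
2q\,X^2q-(Xq)^2+4\kappa q^2=\frac{4\pi^2}{(If)^2}\quad\textrm{almost everywhere on }SM .
\end{equation}
\end{lemma}
\begin{proof}
Let $y_1,y_2$ solve $y''+\kappa y=0$, with Wronskian $W$. Then $y_1^2+y_2^2$ solves
\[ u'''+4\kappa u'+2\kappa'u=0,\qquad 2uu''-(u')^2+4\kappa u^2=4W^2 .\]
By 3) and \eqref{sant}, the locally bounded function $q$ therefore satisfies \eqref{third} in the sense of distributions on $SM$.

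Test this equation against $Pu$, with $u\in C_c^\infty(M)$. We get $\int_Mq\,Lu\dvol=0$, where $Lu(x):=\int_{S_xM}P^tPu\,dv$ and $P^t$ is the transpose of $P$. Now $L$ is a differential operator of order $6$ on $M$, with smooth coefficients and principal symbol $\int_{S_xM}\cjg\xi,v\cjd^6\,dv$. It is elliptic, so $q$ is smooth. The identity \eqref{integral} then follows from 3).
\end{proof}

\begin{lemma}\label{constant}
The metric $g$ has constant sectional curvature.
\end{lemma}
\begin{proof}
Let $n\geq3$. By 1) and continuity, the curvature operator on $v^\perp$ is $\kappa(x,v)\Id$ for all $(x,v)\in SM$. Hence $\kappa(x,v)=\kappa(x,w)$ whenever $v\perp w$. Any two unit vectors have a common unit normal, so the sectional curvature depends only on $x$, and Schur's theorem applies.

Let $n=2$, so that $\kappa$ is the Gauss curvature $K$. The left hand side of \eqref{integral} is $B(v,v)$, where
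\[ B:=2q\nabla^2q-dq\otimes dq+4Kq^2g .\]
The form $B$ is non-negative, and \eqref{euler} becomes $4\pi^2\int_{S_xM}B(v,v)^{-1}dv=c\,q(x)^{-1/2}$. For almost all $x$ this is finite. Then $B$ is positive definite at $x$ and the integral equals $2\pi(\det B)^{-1/2}$. By continuity,
\begin{equation}\label{detB}
\det B=c'q\quad\textrm{on }M,\textrm{ for some }c'>0 .
\end{equation}

We now work in an orthonormal frame on the dense open set $\{q>0\}$. Write $q_a$, $K_a$ for the first derivatives and $H:=\nabla^2q$. The equation \eqref{third} gives the total symmetrization of $\nabla_aH_{bc}$, and the Ricci identity gives
\[ \nabla_aH_{bc}-\nabla_bH_{ac}=K(q_bg_{ac}-q_ag_{bc}).\]
These two conditions determine $\nabla H$, and they are satisfied by
\[ \nabla_aH_{bc}=-K(2q_ag_{bc}+q_bg_{ac}+q_cg_{ab})-\tfrac23q\,(K_ag_{bc}+K_bg_{ac}+K_cg_{ab}).\]
Differentiate $B$, insert this formula, and replace $H$ by $(B+dq\otimes dq)/(2q)-2Kqg$. The terms containing $K$ undifferentiated cancel, as do the cubic terms in $dq$. We are left with
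\[ \nabla_aB_{bc}=\frac{1}{2q}\big(2q_aB_{bc}-q_bB_{ac}-q_cB_{ab}\big)+\frac43q^2\big(2K_ag_{bc}-K_bg_{ac}-K_cg_{ab}\big).\]
Contracting with $(B^{-1})^{bc}$ yields
\[ d\log\det B=\frac{dq}{q}+\frac83q^2\Big((\tr B^{-1})\Id-B^{-1}\Big)dK .\]
By \eqref{detB}, the last term vanishes. In dimension $2$, the matrix $(\tr B^{-1})\Id-B^{-1}$ has the same eigenvalues as $B^{-1}$, so it is invertible. Thus $dK=0$ on a dense set, and $K$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, ii)]
Let $f$ be an extremizer. By Lemma \ref{constant}, $\kappa$ is constant. Consider a geodesic on which 2) holds, with interval of definition $\Lambda$.

If $\kappa\leq0$, the function $\phi$ is convex. If it were not constant, it would grow at least linearly toward one end of $\Lambda$, and $\int\phi^{-2}$ would converge there. So $\phi$ is constant, $\kappa=0$ and $\Lambda=\R$. If $\kappa>0$, we rescale the metric to have $\kappa=1$; both sides of \eqref{main} scale in the same way. Then $\Lambda$ is bounded and $\phi$ must vanish at both ends, so $\Lambda$ has length $\pi$.

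Fix $x\in M$. The map $\exp_x$ is a diffeomorphism from a star-shaped domain onto $M$, and for $\kappa=1$ this domain lies in the open ball of radius $\pi$. Normal coordinates therefore identify $M$ isometrically with an open subset $\Omega$ of $\R^n$ or $\mathbb{S}^n$. Any two points of $\Omega$ are joined by a geodesic in $\Omega$, which has length less than $\pi$ in the second case. So $\Omega$ is a convex open subset of a model space $M_0$, which is either $\R^n$ or an open hemisphere.

We have shown that almost every maximal geodesic of $M_0$ that meets $\Omega$ is contained in $\Omega$. If $\Omega\neq M_0$, convexity implies that $M_0\setminus\overline\Omega$ is a non-empty open set. The geodesics joining it to $\Omega$ have positive measure, which is a contradiction. Hence $M=M_0$.

On $\R^n$, the equation \eqref{third} says that the third derivatives of $q$ vanish, so $q(x)=Q(1,x)$ for a quadratic form $Q\geq0$. On the hemisphere it reads $X^3q+4Xq=0$. The extension of $q$ to the half-space that is homogeneous of degree $2$ is then quadratic on each plane through $0$. Its third derivatives vanish, so it is a quadratic form $Q\geq0$. In both cases $\|f\|_{L^p}^p$ is the integral of $Q^{-(n+1)/2}$ over a hemisphere, by central projection in the first case. This integral is finite only if $Q$ is definite.

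Conversely, let $M$ and $f$ be as in the statement. On a line of $\R^n$ we take $\phi=1$ and $\sigma=t$. On a geodesic of the unit hemisphere, parametrized by $|t|<\pi/2$, we take $\phi=\cos t$ and $\sigma=\tan t$. Then \eqref{lower} is an equality, $\sigma$ is onto $\R$, and $f\phi^2$ has the form $c/(a^2+(\sigma-b)^2)$. So \eqref{lineineq} is an equality on every geodesic. Since $\exp_x$ is onto, both inequalities in \eqref{chain} are equalities.
\end{proof}

\section{Conjugate points and kinetic transport}

\subsection{Detection of conjugate points}

We apply Proposition \ref{test} with a function $h$ supported near a caustic of $x_0$.

\begin{proof}[Proof of Theorem \ref{th2}]
Let $t_0>0$ be a conjugate time along $\gamma_{z_0}$, with $z_0=(x_0,v_0)$. Conjugate times are isolated. By the Morse index theorem, for each small $\eta>0$, every $\gamma_z$ with $z$ close enough to $z_0$ has a conjugate time in $(t_0-\eta,t_0+\eta)$.

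Suppose first that any two conjugate points coincide as points of $M$. For $z$ near $z_0$ and all small $s$, the geodesic $\gamma_z$ then returns to $\gamma_z(s)$ at a later time. A non-periodic geodesic has only transversal self-intersections, hence only countably many. So $\gamma_z$ is periodic for all $z$ near $z_0$. If $f$ is the indicator function of a small ball around $x_0$, then $If=\infty$ on an open subset of $SM$ over this ball, and $\|I\|=\infty$.

We may thus assume that $\gamma_{z_0}(t_0)\neq x_0$. Choose $\delta$ as in Proposition \ref{test}, and a neighborhood $\mc{U}=(t_0-\eta,t_0+\eta)\times V$ of $(t_0,v_0)$ in $\R\times S_{x_0}M$ such that $e(t,v):=\exp_{x_0}(tv)$ maps $\mc{U}$ into $\{r>2\delta\}$. After shrinking $V$, the smooth function $j(t,v):=J_{(x_0,v)}(0,t)$ has a zero in $(t_0-\eta,t_0+\eta)$ for every $v\in V$. Its zeros in $t$ are isolated and $2/(n-1)\geq1$, so
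\begin{equation}\label{diverge}
\int_{\mc{U}\cap\{j\neq0\}}|j|^{-2/(n-1)}\,dt\,dv=\infty .
\end{equation}

Let $\mc{K}\subset\mc{U}\cap\{j\neq0\}$ be compact. The map $e$ is a local diffeomorphism near $\mc{K}$, so the function
\[ \varrho(y):=\sum_{(t,v)\in\mc{K},\ e(t,v)=y}|j(t,v)|^{-1} \]
is bounded, with compact support in $\{r>2\delta\}$. It is the density of the push-forward of $1_{\mc{K}}\,dt\,dv$ by $e$. For every $h\geq0$ we thus have
\begin{equation}\label{Ihrho}
\int_{S_{x_0}M}Ih\,dv\geq\int_Mh\varrho\dvol .
\end{equation}
The dual exponent of $p$ is $p'=1+2/(n-1)$, and $\varrho\circ e\geq|j|^{-1}$ on $\mc{K}$. Therefore
\[ \int_M\varrho^{p'}\dvol=\int_{\mc{K}}(\varrho\circ e)^{2/(n-1)}\,dt\,dv\geq\int_{\mc{K}}|j|^{-2/(n-1)}\,dt\,dv .\]

Fix $\theta>0$ so small that $c_1:=n\alpha\theta-C_n\omega_n\theta^p>0$. For $h=\theta\varrho^{p'-1}$ we get
\[ n\alpha\int_Mh\varrho\dvol-C_n\omega_n\|h\|_{L^p}^p=c_1\int_M\varrho^{p'}\dvol .\]
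By \eqref{diverge}, this exceeds the constant $C_0$ of Proposition \ref{test} when $\mc{K}$ is large enough. The left hand side is continuous in $h\in L^p$. So it also exceeds $C_0$ for some continuous $h\geq0$ with compact support in $\{r>2\delta\}$. Proposition \ref{test} and \eqref{Ihrho} now give $N(f_\eps+h)>C_n\|f_\eps+h\|_{L^p}^{n+1}$ for small $\eps$.

The last statement follows from this and Theorem \ref{th1}, since a complete simply connected manifold without conjugate points is geodesically injective.
\end{proof}

\subsection{The Strichartz estimate}

Here we use Proposition \ref{line} with $d=n$, keeping the tangential Jacobi fields.

\begin{proof}[Proof of Theorem \ref{th3}]
For $f\geq0$ on $\R\times M$ and $z\in TM$, set $Tf(z):=\int_\R f(t,\gamma_z(t))\,dt$. The flow preserves the Liouville measure $dz$ of $TM$, so $\int_{\R\times M}f\rho_F=\int_{TM}F\,Tf\,dz$. By duality, it suffices to prove that
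\begin{equation}\label{dual}
\int_{TM}(Tf)^{n+2}\,dz\leq\frac{C_{n+1}}{2}\Big(\int_{\R\times M}f^{\frac{n+2}{2}}\,dt\dvol\Big)^2
\end{equation}
and that the constant is optimal.

Let $R$ be the curvature operator along $\gamma_z$ in a full parallel frame. It has no conjugate points on $\R$. For $s<t$, the map $z\mapsto(\gamma_z(s),\gamma_z(t))$ is a diffeomorphism from $TM$ to $M\times M$, with Jacobian $J(s,t)$. Put $u(t):=\int_Mf(t,\cdot)^{(n+2)/2}\dvol$. Integrating \eqref{lineineq} over $TM$ gives
\[ \int_{TM}(Tf)^{n+2}\,dz\leq C_{n+1}\iint_{s<t}u(s)u(t)\,ds\,dt=\frac{C_{n+1}}{2}\Big(\int_\R u\Big)^2,\]
which is \eqref{dual}.

On $\R^n$, let $T_0$ denote the corresponding operator. The function $(1+t^2+|x|^2)^{-1}$ gives equality in \eqref{lineineq} on each trajectory, hence in \eqref{dual}. By density, there are continuous compactly supported $f\geq0$ on $\R\times\R^n$ that come arbitrarily close to equality. For such an $f$, set $f_\eps(t,x):=f(t/\eps,x/\eps)$ in normal coordinates centered at a point of $M$. The rescaled metrics converge to the Euclidean metric in $C^\infty_{\rm loc}$, so $\eps^{-1}Tf_\eps(\eps y,\xi)\to T_0f(y,\xi)$ pointwise. Divide \eqref{dual} for $f_\eps$ by $\eps^{2n+2}$ and let $\eps\to0$. By Fatou's lemma, any constant that is admissible on $M$ is admissible for $f$ on $\R^n$. It is therefore at least $C_{n+1}/2$.
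\end{proof}

\end{document}
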